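\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.9cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\1}{\mathbf 1}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\sm}{\setminus}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\Av}{Av}

\title[Facilitated exclusion with stirring]{Cutoff and Hydrodynamics for Facilitated Exclusion with Stirring in Higher Dimensions}
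\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In the facilitated exclusion process (FEP) only particles with an occupied neighbour can jump. We study the model in dimension $d\ge2$ when isolated particles also jump, at a fixed rate $\kappa$. For $\kappa\ne1$ this process is irreversible, no formula for its stationary measures is known, and in general it is not attractive. For $|1-\kappa|<(2d)^{-1/2}$ we show that on the torus of side $N$, at any density in $(0,1)$, the mixing time is of order $N^2\log N$ and cutoff holds with window $O(N^2\log\log N)$. We also classify the translation invariant stationary measures on $\Z^d$, and prove the hydrodynamic limit from arbitrary initial data. The same results hold for all small isotropic gradient perturbations of symmetric exclusion. The proofs replace monotone coupling by a system of particles carrying signed weights, whose $H^{-1}$ energy is dissipated.
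\end{abstract}

\maketitle

\section{Introduction}

The facilitated exclusion process (FEP), or conserved lattice gas, was proposed by Rossi, Pastor--Satorras and Vespignani \cite{RPV} as a model of an absorbing phase transition with a conservation law. Particles occupy distinct sites of a $d$--dimensional lattice. A particle jumps to each empty neighbouring site at rate one, provided that it has an occupied neighbour. Two basic questions are how long the system takes to equilibrate, and which equation governs its density on large scales.

In one dimension both questions have good answers. The hydrodynamic limit was proved in \cite{BESS,BES}. Ayre and Chleboun \cite{AC} showed that at densities in $(1/2,1)$ the mixing time on a segment of length $N$ has order $N^2\log N$, with pre--cutoff, and they conjectured cutoff. On the circle, Erignoux and Massouli\'e \cite{EM} proved cutoff for the transience time, and Massouli\'e \cite{Mas} proved it for the mixing time at these densities. These works rest on mappings to simple exclusion and zero--range processes, which supply explicit stationary measures and monotone couplings.

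No such mapping is known for $d\ge2$. Erignoux, Shapira and Simon \cite{ESS} predict the equation $\partial_t\rho=\Delta\rho_a(\rho)$, where $\rho_a(\rho)$ is the density of active particles in the stationary state of density $\rho$. For a directional version of the rule, Kim, Lee and Seo \cite{KLS} found the density above which the recurrent class is unique, and bounded transience times. The degeneracy of the rates is one obstacle to going further. A second obstacle remains when the degeneracy is removed: the stationary measures are unknown. The entropy methods for hydrodynamic limits \cite{GPV,Yau,KL} need these measures as an input, and the coupling methods that avoid them need attractiveness \cite{GS}. Likewise, the cutoff theorems of Lacoin \cite{Lac} on the circle, and of Chen \cite{Chen} and Hermon, Kozma and Salez \cite{HKS} on higher dimensional tori, use the special structure of the symmetric simple exclusion process (SSEP).

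This article addresses the second obstacle. We let isolated particles jump at a rate $\kappa$ which does not depend on $N$. For $\kappa<1$ this amounts to superposing the FEP and the SSEP. When $|1-\kappa|<(2d)^{-1/2}$, so for $1/2<\kappa<3/2$ in the plane, we prove cutoff at a time of order $N^2\log N$ (Theorem \ref{th:cutoff}). We show that there is exactly one translation ergodic stationary measure at each density (Theorem \ref{th:stat}), and we derive the analogue of the equation predicted in \cite{ESS} (Theorem \ref{th:hydro}). The proofs also cover every small perturbation of the SSEP which satisfies the same gradient condition as the FEP. They use neither reversibility, nor attractiveness, nor prior information on the stationary measures. We know of no published results of this kind for a conservative exclusion process which lacks all three. The degenerate case $\kappa=0$ is not covered.

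The main tool is an exact representation of the system with $k$ particles by a system with $k+1$ particles which carry real weights (Section \ref{sec:map}). For the SSEP the weights give the conditional law of a tagged particle in the interchange process, as in the work of Morris \cite{Mor}. In general they become negative, but their $H^{-1}$ energy still decreases on average. This plays the role that the contraction of coupled interfaces plays for Funaki and Spohn \cite{FS}. The weights can also be steered without changing what they represent. Steering gives a variance bound and a smoothing estimate. The latter is a discrete relative of Bismut's formula \cite{Bis}, with only the low modes controlled, as in Hairer and Mattingly \cite{HM}. The idea of deducing cutoff from variance bounds and smoothing comes from Salez \cite{Sal} and Pedrotti and Salez \cite{PS}.

\section{Notation and results}

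Fix $d\ge2$ and let $\T=(\Z/N\Z)^d$. Distances are graph distances, $x\sim y$ means that $x$ and $y$ are neighbours, and $\Delta\varphi(x)=\sum_{y\sim x}(\varphi(y)-\varphi(x))$. We identify a configuration $\eta$ in $\{0,1\}^{\T}$ or $\{0,1\}^{\Z^d}$ with its set of occupied sites. A jump $(z,y)$ is \emph{allowed} if $z\in\eta$, $y\notin\eta$ and $z\sim y$, and $\eta^{z,y}$ denotes the result. We consider generators
\begin{equation}\label{eq:gen}
\cL u(\eta)=\sum_{z,y}r_{zy}(\eta)\bigl[u(\eta^{z,y})-u(\eta)\bigr],
\end{equation}
where the rates are translation invariant and vanish unless the jump is allowed. The semigroup is denoted by $P_t$. For a local function $f$ put $f_x(\eta)=f(\eta(x+\cdot))$, and write $f_\bullet(\eta)$ for the function $x\mapsto f_x(\eta)$.

\begin{definition}
In the \emph{stirred FEP} with parameter $\kappa>0$, an allowed jump $(z,y)$ has rate $1$ if $z$ has an occupied neighbour, and rate $\kappa$ otherwise.
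\end{definition}

The stirred FEP is irreversible for $\kappa\neq1$, and it is not attractive for $\kappa\notin[1-\frac1{2d},1]$; see Appendix \ref{app}. Let $a_x$ be the jump rate of the particle at $x$, with $a_x=0$ if $x$ is empty. Since $a_x=a_y$ for adjacent particles, the current from $x$ to a neighbour $y$ is $a_x-a_y$. Hence
\begin{equation}\label{eq:grad}
\cL\,\eta(x)=\Delta a_\bullet(x).
\end{equation}

\begin{definition}\label{def:adm}
Suppose that \eqref{eq:grad} holds for a local function $a$ with $a(\emptyset)=0$. Let $R\ge2$ be an integer such that $a$ and the rates $r_{0y}$ depend only on sites within distance $R/2$ of the origin. The rates are \emph{admissible} in either of the following cases.
\begin{itemize}
\item[(A)] The process is the stirred FEP and $2d(1-\kappa)^2<1$.
\item[(B)] $|r_{zy}-1|\le\varepsilon_0$ for all allowed jumps and $|a(\eta)-\eta(0)|\le\varepsilon_0$. Here $\varepsilon_0=\varepsilon_0(d,R)\in(0,1/2)$ is fixed in Lemma \ref{lem:corr}.
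\end{itemize}
\end{definition}

Case (B) contains $\cL_{\rm SSEP}+\varepsilon\cL'$, with $\varepsilon$ small, for any finite range generator $\cL'$ satisfying \eqref{eq:gen} and \eqref{eq:grad}. For example, the rate of a particle may depend on the size of its connected cluster, truncated at a fixed value.

\subsection{Results on mixing}

Let $\Omega_{N,k}$ be the set of configurations on $\T$ with $k$ particles. The process is irreducible on $\Omega_{N,k}$, and we call its stationary law $\mu_{N,k}$. Set
\[
d_{N,k}(t)=\max_{\eta\in\Omega_{N,k}}\norm{P_t(\eta,\cdot)-\mu_{N,k}}_{\rm TV},\qquad
T^{N,k}(\epsilon)=\inf\{t\ge0:d_{N,k}(t)\le\epsilon\}.
\]

\begin{theorem}[Cutoff]\label{th:cutoff}
Let the rates be admissible and $\alpha\in(0,1/2)$. There are constants $c,C>0$ such that for every $\epsilon\in(0,1/2)$, all sufficiently large $N$ and all $k\in[\alpha N^d,(1-\alpha)N^d]$,
\begin{gather*}
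cN^2\log N\le T^{N,k}(1-\epsilon)\le T^{N,k}(\epsilon)\le CN^2\log N,\\
T^{N,k}(\epsilon)-T^{N,k}(1-\epsilon)\le CN^2\log\log N.
\end{gather*}
\end{theorem}

\subsection{Results on stationary measures and hydrodynamics}

A translation invariant law on $\{0,1\}^{\Z^d}$ \emph{has density} $\rho$ if the average of $\eta$ over large cubes converges almost surely to $\rho$.

\begin{theorem}[Stationary measures]\label{th:stat}
Let the rates be admissible.
\begin{itemize}
\item[(a)] For each $\rho\in[0,1]$ the process on $\Z^d$ has exactly one translation invariant stationary measure $\mu_\rho$ with density $\rho$. It is ergodic under translations. Every translation invariant stationary measure is a mixture of the $\mu_\rho$.
\item[(b)] If $\nu$ has density $\rho$ and $f$ is local, then $T^{-1}\int_0^T|\nu P_tf-\mu_\rho(f)|^2dt\to0$ as $T\to\infty$.
\item[(c)] The map $\rho\mapsto\mu_\rho(f)$ is Lipschitz for each local $f$. There is $c>0$ such that $\Phi(\rho):=\mu_\rho(a)$ satisfies $\Phi(\rho')-\Phi(\rho)\ge c(\rho'-\rho)$ for $\rho\le\rho'$.
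\end{itemize}
\end{theorem}

\begin{theorem}[Hydrodynamic limit]\label{th:hydro}
Let the rates be admissible. Start from any configurations whose empirical measures $N^{-d}\sum_x\eta(x)\delta_{x/N}$ converge weakly to $\varrho_0(x)dx$ on $(\mathbb R/\Z)^d$. For each $t\ge0$ the empirical measure of $\eta_{tN^2}$ converges in probability to $\varrho(t,x)dx$, where $\varrho$ is the unique $[0,1]$--valued weak solution of
\[
\partial_t\varrho=\Delta\Phi(\varrho),\qquad\varrho(0,\cdot)=\varrho_0.
\]
\end{theorem}

For the stirred FEP, $\Phi(\rho)=\kappa\rho+(1-\kappa)\rho_a(\rho)$, where $\rho_a(\rho)$ is the density under $\mu_\rho$ of particles with an occupied neighbour.

\begin{remark}
We expect the cutoff to occur at time $dN^2\log N/(8\pi^2\Phi'(\rho))$ when $k/N^d\to\rho$, but we do not prove this. The directional rule of \cite{KLS} has a different function $a$ in each direction, so it falls outside Definition \ref{def:adm} even with stirring.
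\end{remark}

\subsection{Norms}

From now on the rates are admissible and $N$ is large. Constants $c,C>0$ may depend on the rates and on $\alpha$, and subscripts show any further dependence. We write $\ip{\cdot,\cdot}$ and $\norm\cdot$ for the inner product and norm of $\ell^2(\T)$ with counting measure.

Let $\Pi_I$ be the spectral projection of $-\Delta$ onto an interval $I$. The smallest positive eigenvalue is $\lambda_1\asymp N^{-2}$. Since $d\ge2$, at most $C\lambda N^d$ eigenvalues lie in $(0,\lambda]$. Let $G$ equal $(-\Delta)^{-1}$ on functions of mean zero and vanish on constants. For $T\ge1$ let $G_T=(T^{-1}-\Delta)^{-1}$, and put
\[
\norm\varphi_{-1}^2=\ip{\varphi,G\varphi},\qquad\norm\varphi_{-1,T}^2=\ip{\varphi,G_T\varphi},\qquad g_T=G_T(0,0).
\]
Then $(4d+1)^{-1}\norm\varphi^2\le\norm\varphi_{-1,T}^2\le T\norm\varphi^2$, and the eigenvalue count gives
\[
G(0,0)\le C\log N,\qquad c\le g_T\le C\bigl(\log(1+T)+TN^{-d}\bigr).
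\]
Given a partition of $\T$ into boxes with sides in $[\ell,2\ell]$, let $\Av_\ell$ average over each box. The Poincar\'e inequality on boxes and its dual read
\begin{equation}\label{eq:box}
\norm{\varphi-\Av_\ell\varphi}^2\le C\ell^2\ip{\varphi,-\Delta\varphi},\qquad
\norm{\varphi-\Av_\ell\varphi}_{-1}\le C\ell\norm\varphi.
\end{equation}
In particular
\begin{equation}\label{eq:box2}
T^{-1}\norm\varphi_{-1,T}^2\le2\norm{\Av_\ell\varphi}^2+C\ell^2T^{-1}\norm\varphi^2.
\end{equation}

\section{FEP with weights}

Throughout this section we work on $\T$. All allowed jumps have rates in $[1/2,3/2]$. For a single particle at the origin of $\Z^d$, the function $a_\bullet$ has finite support, and by \eqref{eq:grad} its Laplacian is supported in the unit ball. Looking at an extreme point of the support in each coordinate direction shows that $a_\bullet=\kappa\delta_0$ for some $\kappa$. So in case (B), too, a lone particle jumps at one rate $\kappa$ in every direction. In case (A) we set $R=2$ and $\varepsilon_0=0$.

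\subsection{Mapping to weighted particles}\label{sec:map}

The idea is to run the process with one particle too many, and to record with signed weights which particle should be removed. A \emph{weighted configuration} is a pair $(\eta,v)$, where $v:\T\to\mathbb R$ vanishes outside $\eta$. Its \emph{mass} is $M=\sum_xv(x)$. For a function $u$ of the configuration put
\[
U(v,u)=\sum_{x\in\eta}v(x)\,u(\eta\sm x).
\]
For an allowed jump $(z,y)$ and $x\in\eta\sm z$ let
\[
\beta^x_{zy}=1-\frac{r_{zy}(\eta\sm x)}{r_{zy}(\eta)},\qquad
J_{zy}v=v(z)(\delta_y-\delta_z)+\sum_{x\in\eta\sm z}\beta^x_{zy}v(x)(\delta_y-\delta_x).
\]
A \emph{control} is a predictable family of real numbers $h=(h_{zy})$, indexed by the allowed jumps. We write $|h|^2=\sum r_{zy}h_{zy}^2$. Given a control, the process $(\eta_t,v_t)$ evolves as follows.
\begin{itemize}
\item The configuration $\eta_t$ is the Markov process with generator $\cL$.
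\item At a jump $(z,y)$, the function $v$ becomes $v+J_{zy}v+h_{zy}\delta_y$.
\item Between jumps,
\[
\dot v=\sum_{x,z\in\eta,\;x\ne z}v(x)\Bigl[r_{zx}(\eta\sm x)-\sum_yr_{zy}\beta^x_{zy}\Bigr](\delta_z-\delta_x)-\sum_{z,y}r_{zy}h_{zy}\delta_z.
\]
\end{itemize}
We call the generator $\cA^h$, and write $\cA$ when $h=0$. The mass is a martingale with jumps $h_{zy}$, so
\begin{equation}\label{eq:mass}
\E(M_t-M_0)^2=\E\int_0^t|h_s|^2ds.
\end{equation}
Our controls will be linear in $v$, or in a second set of weights on the same particles, with coefficients that are bounded for fixed $N$. All moments are therefore finite and Dynkin's formula applies. Unless a control is mentioned, $h=0$.

\begin{lemma}\label{lem:rep}
For every control and every $u$, the process $U(v_s,P_{t-s}u)$, $0\le s\le t$, is a martingale.
\end{lemma}

\begin{proof}
We show that $\cA^hU(v,u)=U(v,\cL u)$. The terms containing $h$ cancel because $\eta^{z,y}\sm y=\eta\sm z$. By linearity take $v=\delta_x$. A jump of $x$ leaves $U$ unchanged. A jump $(z,y)$ with $z\ne x$ changes it by
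\[
(1-\beta^x_{zy})\bigl[u(\eta^{z,y}\sm x)-u(\eta\sm x)\bigr]+\beta^x_{zy}\bigl[u(\eta\sm z)-u(\eta\sm x)\bigr].
\]
After multiplication by $r_{zy}$, the second part cancels the $\beta$ term of $\dot v$. What remains is
\[
\sum_{z\ne x,\;y\notin\eta}r_{zy}(\eta\sm x)\bigl[u(\eta^{z,y}\sm x)-u(\eta\sm x)\bigr]
+\sum_zr_{zx}(\eta\sm x)\bigl[u(\eta\sm z)-u(\eta\sm x)\bigr],
\]
which is $\cL u(\eta\sm x)$.
\end{proof}

For local $f$ define $A^fv=\sum_xv(x)\bigl(f_\bullet(\eta)-f_\bullet(\eta\sm x)\bigr)$, and put $A=A^a$. When $h=0$ the mass is constant, so Lemma \ref{lem:rep} gives
\begin{equation}\label{eq:deriv}
\sum_xv_0(x)\bigl(P_tf_\bullet(\eta_0)-P_tf_\bullet(\eta_0\sm x)\bigr)=\E[A^fv_t].
\end{equation}
For $f=\eta(0)$ we have $A^fv=v$. Differentiating at $t=0$ and using \eqref{eq:grad} yields
\begin{equation}\label{eq:drift}
\cA v=\Delta Av.
\end{equation}

Let $\gap(x)$ be the distance from $x\in\eta$ to the nearest other particle, and put
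\[
\norm v_{(p)}^2=\sum_{x\in\eta:\ \gap(x)\le p}v(x)^2.
\]
Suppose that $p$ is at least the diameter of the support of $f$. A particle with $\gap(x)>p$ then contributes to $A^fv$ as if it were alone. Hence
\begin{equation}\label{eq:split}
A^fv=k_f*v+B^fv,\qquad\norm{B^fv}\le C_f\norm v_{(p)},
\end{equation}
where $k_f$ is a deterministic kernel of finite support. In particular $A=\kappa+B$ with $\norm{Bv}\le C\norm v_{(R)}$.

\subsection{Dissipation}

Let $K\ge0$ be a function of $\Delta$ such that $\Delta K$ has operator norm at most $2$. By \eqref{eq:drift},
\begin{equation}\label{eq:quad}
\cA\ip{v,Kv}=2\ip{\Delta Kv,Av}+\sum_{z,y}r_{zy}\ip{J_{zy}v,KJ_{zy}v}.
\end{equation}
Now let $V=\ip{v,Kv}+\sum_x\chi(x,\eta)v(x)^2$ with $|\chi|\le1$, and put $\psi=Kv$. In Fourier variables one sees that $|K(y,y)-K(y,x)|\le C|x-y|^2$. So $\ip{\delta_y,KJ_{zy}v}$ is a bounded combination of the weights near $z$, and expanding the squares gives
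\begin{equation}\label{eq:control}
\cA^hV\le\cA V+2\sum_{z,y}r_{zy}h_{zy}\bigl(\psi(y)-\psi(z)\bigr)+C|h|\norm v+C\bigl(1+K(0,0)\bigr)|h|^2.
\end{equation}
The main part of \eqref{eq:quad} will always be
\[
\cD=\sum_{z\in\eta}\cD_z,\qquad\cD_z=-2v(z)(Av)(z)+\sum_yr_{zy}\norm{J_{zy}v}_{-1}^2.
\]
The next computation is the source of the condition on $\kappa$.

\begin{lemma}\label{lem:diss}
We have $\cD\le-c\norm v_{(1)}^2+C\varepsilon_0\norm v_{(R)}^2$. In case (B) the constants depend only on $d$ and $R$.
\end{lemma}

\begin{proof}
For $y\sim z$, symmetry gives $\norm{\delta_y-\delta_z}_{-1}^2=\omega:=(1-N^{-d})/d$. Let $n_z$ be the number of occupied neighbours of $z$.

Consider case (A), and put $\theta=1-\kappa$. If $n_z\ne1$, removing another particle does not change the rate of $z$. Then
\[
\cD_z=a_z\bigl(-2+(2d-n_z)\omega\bigr)v(z)^2\le-\omega n_zv(z)^2.
\]
Suppose instead that $x$ is the only occupied neighbour of $z$. Put $t=\theta v(x)$ and $s=v(z)+t$. Then $(Av)(z)=s$, and $J_{zy}v=s(\delta_y-\delta_z)+t(\delta_z-\delta_x)$ for $y\ne x$. We sum the squared norm of this expression over all $2d$ neighbours $y$, using $\ip{\Delta\delta_z,G(\delta_z-\delta_x)}=-1$, and subtract the term $y=x$. This gives
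\[
\cD_z=-2(s-t)s+2d\omega(s^2+t^2)-2st-\omega v(z)^2\le-\omega v(z)^2+2d\omega\theta^2v(x)^2.
\]
A given $x$ arises from at most $n_x$ sites $z$. Therefore
\[
\cD\le-\omega(1-2d\theta^2)\sum_xn_xv(x)^2.
\]

In case (B), if $\gap(z)>R$ then $\cD_z=2\kappa(d\omega-1)v(z)^2\le0$. Otherwise $\cD_z$ is a quadratic form in the weights within distance $R/2$ of $z$, and all these particles have gap at most $R$. Its coefficients are within $C\varepsilon_0$ of those of the SSEP, for which $\cD_z\le-\omega n_zv(z)^2$. Summing over $z$ completes the proof.
\end{proof}

Nearby particles become adjacent at a positive rate. We use this to extend the dissipation to any fixed gap.

\begin{lemma}\label{lem:corr}
If $\varepsilon_0(d,R)$ is small enough, then for every $p\ge R$ there is a function $Z_p=\sum_x\chi_p(x,\eta)v(x)^2$, with $0\le\chi_p\le(8d+2)^{-1}$, such that
\[
\cD-\cA Z_p\le-c_p\norm v_{(p)}^2.
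\]
\end{lemma}

\begin{proof}
Let $\Gamma=12d+3$, $\chi(x)=\Gamma^{-\gap(x)}\1_{\gap(x)\le p}$ and $Z=\sum\chi(x)v(x)^2$. Follow a particle $x$ with $2\le\gap(x)\le p$, and fix a nearest particle $x'$. At rate at least $1/2$ the particle $x$ jumps towards $x'$, which multiplies $\chi$ by $\Gamma$. The value of $\chi$ can decrease only when $x$ or $x'$ jumps, which happens at rate at most $6d$. So $\chi$ has drift at least $\chi$. Its drift is at least $-6d$ if $\gap(x)=1$, and is nonnegative if $\gap(x)>p$.

The weights carried by the particles also change. Transfers between adjacent particles have bounded coefficients. All other transfers have coefficients $O(\varepsilon_0)$ and involve only particles with gap at most $R$. Hence
\[
\cA Z\ge Z-C\norm v_{(1)}^2-C\varepsilon_0\norm v_{(R)}^2,
\]
with $C$ independent of $p$. Also $2Z\ge\Gamma^{-R}\norm v_{(R)}^2+\Gamma^{-p}\norm v_{(p)}^2$. By Lemma \ref{lem:diss} we may take $Z_p=\beta_0Z$, choosing first $\beta_0$ and then $\varepsilon_0$ small, independently of $p$.
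\end{proof}

\begin{prop}\label{prop:energy}
For $T\ge1$, $p\ge R$ and any control,
\begin{equation}\label{eq:energy}
\sup_{t\le T}\E\norm{v_t}_{-1,T}^2+\E\int_0^T\norm{v_t}_{(p)}^2dt\le C_p\Bigl(\norm{v_0}_{-1,T}^2+T\,\E\int_0^T|h_t|^2dt\Bigr).
\end{equation}
Moreover
\begin{equation}\label{eq:energy0}
\cA\bigl(\norm v_{-1}^2-Z_R\bigr)\le-c\norm v_{(R)}^2+2N^{-d}M\ip{1,Av}.
\end{equation}
\end{prop}

\begin{proof}
Inequality \eqref{eq:energy0} follows from \eqref{eq:quad} with $K=G$ and Lemma \ref{lem:corr}. Now take $K=G_T$. Since $J_{zy}v$ has mean zero, $\norm{J_{zy}v}_{-1,T}\le\norm{J_{zy}v}_{-1}$. Thus
\[
\cA\norm v_{-1,T}^2\le\cD+\frac2T\ip{G_Tv,Av}\le\cD+\frac{2\kappa}T\norm v_{-1,T}^2+\frac C{\sqrt T}\norm v_{-1,T}\norm v_{(R)}.
\]
The function $V=\norm v_{-1,T}^2-Z_p$ lies between $\frac12\norm v_{-1,T}^2$ and $\norm v_{-1,T}^2$. The terms in \eqref{eq:control} that contain $h$ are at most $C|h|\norm v_{-1,T}+CT|h|^2$. Therefore
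\[
\cA^hV\le C_pT^{-1}V-\tfrac12c_p\norm v_{(p)}^2+CT|h|^2,
\]
and Gronwall's lemma gives \eqref{eq:energy}.
\end{proof}

For $u:\Omega_{N,k}\to\mathbb R$ with $k<N^d$, define
\[
\Lip(u)=\sup\bigl\{U(v,u):\ \eta\in\Omega_{N,k+1},\ M=0,\ \norm v_{-1}\le1\bigr\}.
\]
Define $\Lip_T(u)$ in the same way with the norm $\norm\cdot_{-1,T}$. When $M=0$, \eqref{eq:energy0} shows that $\norm{v_t}_{-1}^2-Z_R$ is a supermartingale, and it is at least $\frac12\norm{v_t}_{-1}^2$. With Lemma \ref{lem:rep} we obtain, for all $t\ge0$,
\begin{equation}\label{eq:contr}
\E\norm{v_t}_{-1}^2\le2\norm{v_0}_{-1}^2,\qquad\Lip(P_tu)\le\sqrt2\Lip(u).
\end{equation}

\subsection{Stability and concentration}

We first compare two initial conditions, by interpolating through product measures.

\begin{prop}\label{prop:stab}
For local $f$, $T\ge1$ and any configurations $\eta,\zeta$ on $\T$,
\[
\int_0^T\norm{P_tf_\bullet(\eta)-P_tf_\bullet(\zeta)}^2dt\le C_f\bigl(\norm{\eta-\zeta}_{-1,T}^2+g_TN^d\bigr).
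\]
\end{prop}

\begin{proof}
Start from any weighted configuration. By \eqref{eq:drift}, $\bar v_t=\E v_t$ solves $\partial_t\bar v=\kappa\Delta\bar v+\Delta\E[Bv_t]$, so
\[
\frac d{dt}\norm{\bar v_t}_{-1,T}^2\le-\kappa\norm{\bar v_t}^2+\frac{2\kappa}T\norm{\bar v_t}_{-1,T}^2+C\,\E\norm{v_t}_{(R)}^2.
\]
Together with \eqref{eq:energy} and \eqref{eq:split} this gives
\begin{equation}\label{eq:linstab}
\int_0^T\norm{\E[A^fv_t]}^2dt\le C_f\norm{v_0}_{-1,T}^2.
\end{equation}

For $s\in(0,1)$ let $\xi$ have independent coordinates with means $p_s=(1-s)\eta+s\zeta$. Put $v^s=(\zeta-\eta)\xi/p_s$, with $v^s=0$ where $\eta=\zeta$. Differentiating the product measure in $s$ shows that, for any function $F$,
\[
F(\zeta)-F(\eta)=\int_0^1\E\sum_xv^s(x)\bigl(F(\xi)-F(\xi\sm x)\bigr)ds.
\]
The coordinates of $v^s$ are independent, with means $\zeta-\eta$ and variances at most $1/(s(1-s))$. Hence
\[
\E\norm{v^s}_{-1,T}^2\le\norm{\eta-\zeta}_{-1,T}^2+\frac{g_TN^d}{s(1-s)}.
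\]
Take $F=P_tf_\bullet$, and apply \eqref{eq:deriv}, \eqref{eq:linstab} and Minkowski's inequality in $L^2([0,T]\times\T)$. The claim follows since $(s(1-s))^{-1/2}$ is integrable.
\end{proof}

To bound a variance, we choose a control for which the mass reproduces the martingale of interest.

\begin{prop}\label{prop:var}
Let $\zeta\in\Omega_{N,k}$ with $k<N^d$, and let $T\ge1$. For $t\le T$ and $u:\Omega_{N,k}\to\mathbb R$, the variance of $u$ under $P_t(\zeta,\cdot)$ is at most $CTg_T\Lip_T(u)^2$.
\end{prop}

\begin{proof}
Choose $x_0\notin\zeta$, and run uncontrolled weights $w_s$ from $\eta_0=\zeta\cup\{x_0\}$ and $w_0=\delta_{x_0}$. They have mass one. The martingale $X_s=U(w_s,P_{t-s}u)$ starts at $X_0=P_tu(\zeta)$. Let $h_{zy}$ be the change in $X$ that the jump $(z,y)$ would cause, with $h=0$ after time $t$. On the same particles run weights $v_s$ with $v_0=0$ and control $h$. Their mass is $M_s=X_s-X_0$.

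Lemma \ref{lem:rep} gives $\E U(v_t,u)=0$, and $M_tw_t-v_t$ has mass zero. By \eqref{eq:energy}, \eqref{eq:mass} and $g_T\le T$,
\begin{align*}
\E M_t^2=\E[M_tX_t]=\E U(M_tw_t-v_t,u)
&\le\Lip_T(u)\,\E\bigl[|M_t|\norm{w_t}_{-1,T}+\norm{v_t}_{-1,T}\bigr]\\
&\le C\Lip_T(u)\bigl(T\,\E M_t^2\bigr)^{1/2}.
\end{align*}
So $\E M_t^2\le CT\Lip_T(u)^2$.

Let $\bar u$ be the average of $u(\eta_t\sm x)$ over $x\in\eta_t$. Put $\varphi(x)=u(\eta_t\sm x)-\bar u$ on $\eta_t$, and $\varphi=0$ elsewhere. Then $\norm\varphi^2=U(\varphi,u)\le\sqrt T\Lip_T(u)\norm\varphi$. By Lemma \ref{lem:rep} applied to $(u-X_0)^2$, the variance equals
\[
\E\sum_xw_t(x)\bigl(u(\eta_t\sm x)-X_0\bigr)^2=\E\Bigl[\sum_xw_t(x)\varphi(x)^2+M_t^2-(X_t-\bar u)^2\Bigr].
\]
This is at most $CT\Lip_T(u)^2(1+\E\norm{w_t})$. Finally $\E\norm{w_t}\le Cg_T^{1/2}$ by \eqref{eq:energy}, and $g_T\ge c$.
\end{proof}

If $M=0$ then $U(v,\ip{\varphi,f_\bullet})=-\ip{\varphi,A^fv}$. Hence
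\begin{equation}\label{eq:lipex}
\Lip_T(\ip{\varphi,\eta})^2\le\ip{\varphi,(T^{-1}-\Delta)\varphi},\qquad\Lip_T(\ip{\varphi,f_\bullet})\le C_f\norm\varphi.
\end{equation}
The following lemma takes the place of the two--block estimate of \cite{GPV}.

\begin{lemma}\label{lem:two}
Start from any configuration $\eta$, and let $m_t=\E\eta_t$. For $T\ge1$,
\begin{equation}\label{eq:H1}
\int_0^T\ip{m_t,-\Delta m_t}dt\le Cg_TN^d.
\end{equation}
For $N^2\le T\le N^2\log^2N$ and $N^{-1}\le\lambda\le1$,
\begin{equation}\label{eq:two}
\frac1T\int_0^T\E\norm{\Pi_{[0,\lambda]}(\eta_t-m_t)}^2dt\le C\lambda^{1/3}N^d.
\end{equation}
\end{lemma}

\begin{proof}
If $\zeta$ is a unit translate of $\eta$, then $\norm{\eta-\zeta}_{-1,T}^2\le N^d$. Proposition \ref{prop:stab} with $f=\eta(0)$ therefore gives \eqref{eq:H1}. Next apply Proposition \ref{prop:var} and \eqref{eq:lipex} to each function in a real orthonormal eigenbasis of $\Delta$. For $S\ge1$, $t\le S$ and any $\lambda>0$ we get
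\begin{equation}\label{eq:modes}
\E\norm{\Pi_{[0,\lambda]}(\eta_t-m_t)}^2\le Cg_S(1+\lambda S)\lambda N^d.
\end{equation}

Let $N^{-4/3}\le\lambda\le1$ and $S=\lambda^{-3/2}\le N^2$. By \eqref{eq:H1} and \eqref{eq:modes},
\[
\frac1S\int_0^S\E\norm{\Pi_{(\lambda/2,\lambda]}\eta_t}^2dt\le Cg_S\Bigl(\frac1{\lambda S}+\lambda^2S\Bigr)N^d\le C\lambda^{1/3}N^d.
\]
This holds from every initial configuration. By the Markov property it also holds for the average over $[0,T]$, with twice the constant. Centring $\eta_t$ only decreases the left side. Summing over dyadic values of $\lambda$ treats the eigenvalues above $N^{-4/3}$. By \eqref{eq:modes} with $S=T$, the remaining ones contribute at most $CN^{d-2/3}\log^4N$.
\end{proof}

\section{FEP on the infinite lattice}

We use two standard consequences of the graphical construction (see \cite{Lig}). First, if $\nu$ is ergodic under translations then so is $\nu P_t$, since it is a factor of $\nu$ and independent clocks. Second, information travels at finite speed. Precisely, let two processes, each on $\T$ or $\Z^d$, start from configurations that agree within distance $CS$ of $x$. Then their expectations of $f_x$ at any time $t\le S$ differ by at most $C_fe^{-S}$.

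\subsection{Existence and uniqueness}

Lemma \ref{lem:two} prevents phase separation, which gives existence. Uniqueness comes from Proposition \ref{prop:stab}.

\begin{proof}[Proof of Theorem \ref{th:stat}(a) and (b)]
Let $\nu_\rho$ be the Bernoulli product measure on $\T$, and put $\pi_{N,\rho}=N^{-2}\int_0^{N^2}\nu_\rho P_t\,dt$. Let $m_t=\E[\eta_t\mid\eta_0]$ with $\eta_0\sim\nu_\rho$. Then $\E m_t=\rho$ by translation invariance. Proposition \ref{prop:stab}, applied to two independent samples of $\nu_\rho$, gives $\int_0^{N^2}\E\norm{m_t-\rho}^2dt\le CN^d\log N$. So by \eqref{eq:two},
\[
\pi_{N,\rho}\bigl(\norm{\Pi_{[0,\lambda]}(\eta-\rho)}^2\bigr)\le C\lambda^{1/3}N^d,\qquad N^{-1}\le\lambda\le1.
\]
Let $\bar\eta$ be the average of $\eta$ over a fixed box whose sides are at least $\ell$. On modes with eigenvalue above $\lambda$, the squared Fourier multiplier of this average is at most $C/(\ell^2\lambda)$. Taking $\lambda=\ell^{-3/2}$, we find that any local limit point $\mu_\rho$ of $\pi_{N,\rho}$ satisfies
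\begin{equation}\label{eq:blockvar}
\mu_\rho\bigl((\bar\eta-\rho)^2\bigr)\le C\ell^{-1/2}.
\end{equation}
Thus $\mu_\rho$ is translation invariant with density $\rho$. It is stationary because $\pi_{N,\rho}(\cL f)=O(N^{-2})$ for local $f$.

Let $\nu,\nu'$ have densities $\rho,\rho'$. Restrict samples $\eta,\zeta$ of these laws to a cube of side $N\in\ell\Z$, regarded as $\T$. Apply Proposition \ref{prop:stab} and \eqref{eq:box2}, and let $N\to\infty$. Finite speed and Jensen's inequality give
\[
\frac1T\int_0^T|\nu P_tf-\nu'P_tf|^2dt\le C_f\Bigl(\E(\bar\eta-\bar\zeta)^2+\frac{\ell^2+\log(1+T)}T\Bigr),
\]
where the averages are over a cube of side $\ell$. Letting $T\to\infty$ and then $\ell\to\infty$,
\begin{equation}\label{eq:uniq}
\limsup_{T\to\infty}\frac1T\int_0^T|\nu P_tf-\nu'P_tf|^2dt\le C_f(\rho-\rho')^2.
\end{equation}
This proves the uniqueness of $\mu_\rho$ and part (b). In particular $\pi_{N,\rho}\to\mu_\rho$.

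Let $\mu$ be translation invariant and stationary, with ergodic decomposition $\mu=\int\nu\,\mathsf p(d\nu)$. Then $\mu(f)=\int\nu P_tf\,\mathsf p(d\nu)$ for every $t$. Averaging over $t$ and using (b) shows that $\mu$ is a mixture of the $\mu_\rho$.

Finally take $\mu=\mu_\rho$, so that almost every component has density $\rho$. Let $\bar f_\ell$ be the average of $f_x$ over a cube of side $\ell$. Since each $\nu P_t$ is ergodic, stationarity gives
\[
\lim_{\ell\to\infty}\Var_{\mu_\rho}(\bar f_\ell)=\int\bigl(\nu P_tf-\mu_\rho(f)\bigr)^2\mathsf p(d\nu)\qquad\text{for every }t.
\]
By (b) the time average of the right side tends to zero. Hence $\mu_\rho$ is ergodic.
\end{proof}

\subsection{Lower bound on the diffusion coefficient}

The derivative in $\rho$ is represented by weights of positive mass. Their energy stays bounded below, so the last term in \eqref{eq:energy0} must compensate for the dissipation.

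\begin{proof}[Proof of Theorem \ref{th:stat}(c)]
The Lipschitz property follows from \eqref{eq:uniq}. Let $\Phi_N(\rho)=\pi_{N,\rho}(a)$, which converges to $\Phi(\rho)$. Start from $\eta_0\sim\nu_\rho$ and $v_0=\eta_0/\rho$. Put $\bar M=N^{-d}M$ and $X_t=N^{-d}\ip{1,Bv_t}$. Let $\overline\E$ denote expectation combined with the average over $t\in[0,N^2]$. Differentiating the product measure and using \eqref{eq:deriv},
\[
\Phi_N'(\rho)=\overline\E\bigl[N^{-d}\ip{1,Av_t}\bigr]=\kappa+\overline\E X_t.
\]
We integrate \eqref{eq:energy0} over $[0,N^2]$ and divide by $N^{d+2}$. We have $\E\norm{v_0}_{-1}^2\le C\rho^{-1}N^d\log N$, and $\norm v_{-1}^2-Z_R\ge-N^d\bar M^2$ at all times. Also $X_t^2\le CN^{-d}\norm{v_t}_{(R)}^2$. Hence
\[
c\,\overline\E X_t^2\le2\,\overline\E\bigl[\bar M(\kappa\bar M+X_t)\bigr]+o(1),
\]
locally uniformly in $\rho\in(0,1)$. Since $\bar M\to1$ in $L^2$, it follows that $\overline\E X_t^2$ is bounded, and then that
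\[
c\bigl(\Phi_N'(\rho)-\kappa\bigr)^2\le2\Phi_N'(\rho)+o(1).
\]
So $\Phi_N'(\rho)\ge\min(\kappa/2,c\kappa^2/8)-o(1)$. Integrate in $\rho$ and let $N\to\infty$. The endpoints follow by continuity.
\end{proof}

Let $r^{(l)}=r_{0,e_l}+r_{e_l,0}$ be the exchange rate along the $l$--th unit vector. If $0<\rho<1$, then under $\mu_\rho$ some box contains a particle and a hole with positive probability. In unit time the dynamics can then make $0$ occupied and $e_l$ empty. By stationarity and continuity in $\rho$,
\begin{equation}\label{eq:mob}
\mu_\rho(r^{(l)})\ge c\qquad\text{for }\rho\in[\alpha/2,1-\alpha/2]\text{ and }1\le l\le d.
\end{equation}

\section{FEP on the torus}

Section \ref{sec:le} proves a quantitative form of local equilibrium and deduces Theorem \ref{th:hydro}. The lower bound in Theorem \ref{th:cutoff} is in Section \ref{sec:lower}, and the rest of that theorem is in Sections \ref{sec:smooth} and \ref{sec:cutoff}. We write $\Lambda=\log N$.

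\subsection{Local equilibrium}\label{sec:le}

Given an initial configuration $\eta$, let $\rho_t:\T\to[0,1]$ solve
\begin{equation}\label{eq:ode}
\partial_t\rho_t=\Delta\Phi(\rho_t),\qquad\rho_0=\eta,
\end{equation}
and let $\bar\rho=N^{-d}|\eta|$. By Theorem \ref{th:stat}(c) this equation does not increase distances in $\norm\cdot_{-1}$ between solutions of equal mass, and
\begin{equation}\label{eq:odedecay}
\frac d{dt}\norm{\rho_t-\bar\rho}^2\le-c\ip{\rho_t,-\Delta\rho_t},\qquad\norm{\rho_t-\bar\rho}^2\le e^{-ct/N^2}N^d.
\end{equation}
For a profile $b:\T\to[0,1]$, we write $\mu_b(f)$ for the function $x\mapsto\mu_{b(x)}(f)$.

\begin{prop}\label{prop:le}
For every initial configuration, every local $f$ and every $\varphi:\T\to[-1,1]$,
\[
\int_0^{N^2\Lambda^2}\E\bigl|N^{-d}\ip{\varphi,f_\bullet(\eta_t)-\mu_{\rho_t}(f)}\bigr|\,dt\le C_fN^{2-1/40}.
\]
\end{prop}

The idea is to compare $\eta_t$, over a short time, with a configuration glued together from stationary pieces.

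\begin{proof}
Put $T=N^2\Lambda^2$, $\ell=\lceil N^{1/8}\rceil$, $S=\ell^3$ and $L=\ell^4$. Partition $\T$ into large boxes with sides in $[L,2L]$, and each of these into boxes with sides in $[\ell,2\ell]$. Let $m_t=\E\eta_t$ and $b_t=\Av_Lm_t$. We call a nonnegative quantity \emph{negligible} if its expectation, averaged over $t\in[0,T]$ and $s\in[0,S]$, is at most $C_f\ell^{-1/2}N^d$.

By \eqref{eq:box} and \eqref{eq:H1}, $\norm{m_t-b_t}^2$ is negligible. By \eqref{eq:two}, so is
\[
S^{-1}\norm{\eta_t-m_t}_{-1,S}^2\le\norm{\Pi_{[0,\ell^{-2}]}(\eta_t-m_t)}^2+\ell^2S^{-1}N^d.
\]
Construct $\zeta^t$ by filling each large box with an independent sample of $\mu_\rho$, where $\rho$ is the value of $b_t$ on that box. By \eqref{eq:box2} and \eqref{eq:blockvar}, $S^{-1}\norm{\zeta^t-b_t}_{-1,S}^2$ is negligible. Hence $S^{-1}\norm{\eta_t-\zeta^t}_{-1,S}^2$ is negligible. By Proposition \ref{prop:stab}, so is $\norm{P_sf_\bullet(\eta_t)-P_sf_\bullet(\zeta^t)}^2$.

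By finite speed, $\E P_sf_x(\zeta^t)$ is within $C_fe^{-S}$ of $\mu_{b_t(x)}(f)$, except at a fraction $CS/L$ of the sites. Averaging over $\zeta^t$ shows that $\norm{P_sf_\bullet(\eta_t)-\mu_{b_t}(f)}^2$ is negligible. For $f=\eta(0)$, Jensen's inequality then shows that $\norm{m_{t+s}-b_t}^2$ is negligible. Since $\mu_\rho(f)$ is Lipschitz in $\rho$,
\begin{equation}\label{eq:oneblock}
\norm{P_sf_\bullet(\eta_t)-\mu_{m_{t+s}}(f)}^2\quad\text{is negligible.}
\end{equation}

Under our average, $t+s$ has density $1/T$ on $[S,T]$, and times below $S$ may be discarded. So \eqref{eq:oneblock} with $f=a$ shows that $\norm{Y_t}^2$ is negligible, where $Y_t=\E a_\bullet(\eta_t)-\Phi(m_t)$. By \eqref{eq:grad}, $\partial_tm_t=\Delta(\Phi(m_t)+Y_t)$. Therefore
\[
\frac d{dt}\norm{m_t-\rho_t}_{-1}^2=-2\ip{m_t-\rho_t,\Phi(m_t)-\Phi(\rho_t)+Y_t}\le-c\norm{m_t-\rho_t}^2+C\norm{Y_t}^2,
\]
and $\norm{m_t-\rho_t}^2$ is negligible as well.

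Given $\eta_t$, the variable $\ip{\varphi,f_\bullet(\eta_{t+s})}$ has mean $\ip{\varphi,P_sf_\bullet(\eta_t)}$. Its variance is at most $C_fSg_SN^d$, by Proposition \ref{prop:var} and \eqref{eq:lipex}. With \eqref{eq:oneblock} and Cauchy--Schwarz, the integral in the statement is at most $C_fT\ell^{-1/4}\le C_fN^{2-1/40}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:hydro}]
Let $\varphi_N(x)=\varphi(x/N)$ with $\varphi$ smooth. By \eqref{eq:grad},
\[
N^{-d}\ip{\varphi_N,\eta_t-\eta_0}-\int_0^tN^{-d}\ip{\Delta\varphi_N,a_\bullet(\eta_s)}ds
\]
is a martingale with variance $O(tN^{-d-2})$. Since $N^2\Delta\varphi_N$ is bounded, Proposition \ref{prop:le} gives $N^{-d}\ip{\varphi_N,\eta_{tN^2}-\rho_{tN^2}}\to0$ in $L^1$.

It remains to pass to the limit in the deterministic scheme \eqref{eq:ode}. By \eqref{eq:odedecay}, the diffusively rescaled and interpolated solutions are bounded in $L^2_tH^1_x$ on bounded time intervals, with time derivatives bounded in $L^2_tH^{-1}_x$. By the Aubin--Lions lemma they are relatively compact in $L^2$, and every limit point is a weak solution with initial value $\varrho_0$. Weak solutions are unique, because $\Phi$ is increasing and so the $H^{-1}$ distance between two of them is nonincreasing. The integrated form of \eqref{eq:ode} then gives weak convergence at each fixed time.
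\end{proof}

\subsection{Lower bound on the mixing time}\label{sec:lower}

A cosine wave decays at most exponentially under \eqref{eq:ode}, and Proposition \ref{prop:le} lets us follow it until its amplitude is a small negative power of $N$.

\begin{proof}[Proof of the lower bound in Theorem \ref{th:cutoff}]
Let $\varphi(x)=\cos(2\pi(x_1-\frac12)/N)$ and $\bar\rho=kN^{-d}$. Let $\tilde\rho_t$ solve the equation in \eqref{eq:ode} from $\tilde\rho_0=\bar\rho+\alpha\varphi$. It depends only on $x_1$ and is symmetric under $x_1\mapsto1-x_1$. Hence $I_t(j)=\sum_{i=1}^j(\tilde\rho_t(i)-\bar\rho)$ satisfies $I_t(0)=0$, $I_t(N-j)=-I_t(j)$ and
\[
\partial_tI_t(j)=D_t(j)\bigl(I_t(j+1)-2I_t(j)+I_t(j-1)\bigr),
\]
where $D_t(j)\in[c,C]$ is a difference quotient of $\Phi$. The function $I_0(j)$ is a positive multiple of $\sin(2\pi j/N)$. The maximum principle gives $I_t\ge e^{-C\lambda_1t}I_0$ on $0\le j\le N/2$. Summing by parts,
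\[
\ip{\varphi,\tilde\rho_t}=2N^{d-1}\sin\frac\pi N\sum_{j=1}^NI_t(j)\sin\frac{2\pi j}N\ge\frac\alpha2e^{-C\lambda_1t}N^d.
\]

Partition $\T$ into boxes with sides of order $\sqrt N$, and list the sites box by box. Choose $\eta\in\Omega_{N,k}$ whose partial sums along this list are the integer parts of those of $\tilde\rho_0$. The sum of $\eta-\tilde\rho_0$ over each box is at most one in absolute value. So \eqref{eq:box} gives $\norm{\eta-\tilde\rho_0}_{-1}\le CN^{(d+1)/2}$, and therefore $|\ip{\varphi,\rho_t-\tilde\rho_t}|\le CN^{d-1/2}$ for all $t$. For a small constant $c_1$ it follows that $N^{-d}\ip{\varphi,\rho_t}\ge N^{-1/80}$ for $t\le2c_1N^2\Lambda$.

By Proposition \ref{prop:le}, some $t\in[c_1N^2\Lambda,2c_1N^2\Lambda]$ satisfies $\E|N^{-d}\ip{\varphi,\eta_t-\rho_t}|\le CN^{-1/40}$. Now average the same proposition over an initial condition with law $\mu_{N,k}$, and use \eqref{eq:odedecay} on the second half of the time interval. This gives $\mu_{N,k}(|N^{-d}\ip{\varphi,\eta}|)\le CN^{-1/40}$. By Markov's inequality, the event $\{N^{-d}\ip{\varphi,\eta}\ge\frac12N^{-1/80}\}$ shows that $d_{N,k}(t)\to1$.
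\end{proof}

\subsection{Contraction and smoothing}\label{sec:smooth}

The upper bound and the cutoff both come from the following estimates.

\begin{prop}\label{prop:smooth}
There is a constant $C_0$ such that, with $t_0=C_0N^2\log\Lambda$, the following hold for $k\in[\alpha N^d,(1-\alpha)N^d]$ and all $u:\Omega_{N,k}\to\mathbb R$.
\begin{itemize}
\item[(a)] $\Lip(P_{t_0+t}u)\le C(e^{-ct/N^2}+N^{-c})\Lip(u)$ for $0\le t\le N^2\Lambda$.
\item[(b)] $\Lip(P_{t_0+N^2}u)\le CN^{-c}\Lip(u)+C\Lambda^{1/2}N^{-1}\norm u_\infty$.
\end{itemize}
\end{prop}

Lemma \ref{lem:corr} gives no dissipation for a particle that is far from all the others. We therefore wait until the density is flat, after which such a particle soon meets another one. For (b) we also use a control that damps the low modes.

Let $\bar\rho=(k+1)N^{-d}$. Let $\cG$ be the set of $\eta\in\Omega_{N,k+1}$ such that
\[
\Bigl|N^{-d}\sum_xe^{iq\cdot x}\bigl(f_x(\eta)-\mu_{\bar\rho}(f)\bigr)\Bigr|\le\Lambda^{-3d}
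\]
for all $f\in\{\eta(0),a,r^{(1)},\dots,r^{(d)}\}$ and all characters $e^{iq\cdot x}$ with eigenvalue at most $\Lambda^5N^{-2}$. There are at most $C\Lambda^{5d/2}$ such characters. By \eqref{eq:odedecay} we can choose $C_0$ so that $\norm{\rho_t-\bar\rho}\le\Lambda^{-4d}N^{d/2}$ for $t\ge t_0$. Proposition \ref{prop:le} and Markov's inequality then give, from any configuration in $\Omega_{N,k+1}$,
\begin{equation}\label{eq:bad}
\int_{t_0}^{N^2\Lambda^2}\mathbb P(\eta_t\notin\cG)\,dt\le C\Lambda^{6d}N^{2-1/40}.
\end{equation}

Put $s_*=N^2\Lambda^{-3}$, $H=\int_0^{s_*}e^{s\Delta}ds$ and $W=\sum_x(H\eta)(x)v(x)^2$. Note that $0\le H\eta\le s_*$.

\begin{lemma}\label{lem:W}
We have $\cA W\ge(c\1_\cG-C\1_{\cG^c})\norm v^2-Cs_*\norm v_{(R)}^2$.
\end{lemma}

\begin{proof}
Follow a particle $x$ with $\gap(x)>R$. Its weight does not change, and it jumps at rate $\kappa$ in each direction. The other particles have the same rates as in $\eta'=\eta\sm x$. Since $(H\eta)(x)=H(0,0)+(H\eta')(x)$, the drift of this quantity is
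\[
\Delta H\bigl(\kappa\eta'+a_\bullet(\eta')\bigr)(x)=e^{s_*\Delta}\bigl(\kappa\eta'+a_\bullet(\eta')\bigr)(x).
\]
Here we used \eqref{eq:grad}, $\Delta H=e^{s_*\Delta}-1$ and $\eta'(x)=a_x(\eta')=0$. The right side is bounded, and replacing $\eta'$ by $\eta$ changes it by $o(1)$. On $\cG$ we expand it in characters. Those with eigenvalue above $\Lambda^5N^{-2}$ contribute at most $CN^de^{-\Lambda^2}$. The others give $\kappa\bar\rho+\Phi(\bar\rho)+o(1)\ge c$.

If $\gap(x)\le R$, the jumps of the other particles give $(H\eta)(x)$ the drift $\Delta Ha_\bullet(x)+O(s_*)=O(s_*)$. The jumps of $x$ itself also give $O(s_*)$. Finally, transfers of weight involve only particles with gap at most $R$, so they contribute at least $-Cs_*\norm v_{(R)}^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:smooth}]
Let $C_1,C_2$ be large constants and $c_3$ a small constant, chosen in this order. For (a) put $\gamma=\lambda_1/C_1$ and $\gamma'=0$. For (b) put $\gamma=\Lambda N^{-2}$, $\gamma'=c_3\gamma$ and $t=N^2$. Let $\Pi^0$ be the projection on constants, $\Pi^-=\Pi_{(0,C_1\gamma)}$ and $\Pi^+=\Pi_{[C_1\gamma,\infty)}$. In (a) we have $\Pi^-=0$. Define
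\[
K=G+\gamma G^2\Pi^++\Pi^0,\qquad V=\ip{v,Kv}-Z_R-C_2\gamma\Lambda W.
\]
Since $\gamma\Lambda s_*\le1/\Lambda$, we have $V\asymp\norm v_{-1}^2+N^{-d}M^2$ and $\norm v^2\le CV$.

\emph{The drift without control.} Put $Q=\gamma G\Pi^+$. Then $0\le Q\le1/C_1$ and $-\Delta K=1-\Pi^0+Q$. By \eqref{eq:quad},
\[
\cA\ip{v,Kv}=\cD+2\ip{\Pi^0v,Av}-2\ip{Qv,Av}+\gamma\sum_{z,y}r_{zy}\norm{G\Pi^+J_{zy}v}^2.
\]
The last term is at most $C\gamma\Lambda\norm v^2$, because $\norm{G(\delta_y-\delta_x)}^2\le C|x-y|^2G(0,0)$. Writing $A=\kappa+B$ and using $\norm{Qv}^2\le\ip{v,Qv}/C_1$, we also have
\begin{align*}
-2\ip{Qv,Av}&\le-\kappa\ip{v,Qv}+CC_1^{-1}\norm v_{(R)}^2,\\
2\ip{\Pi^0v,Av}&\le CC_1N^{-d}M^2+C_1^{-1}\norm v_{(R)}^2.
\end{align*}
We now apply Lemmas \ref{lem:corr} and \ref{lem:W}. For $C_1$ and $N$ large, Lemma \ref{lem:corr} absorbs all positive multiples of $\norm v_{(R)}^2$. For $C_2$ large we obtain
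\begin{equation}\label{eq:V0}
\cA V\le-\kappa\gamma\norm{\Pi^+v}_{-1}^2-\gamma\Lambda\bigl(\1_\cG-C\1_{\cG^c}\bigr)\norm v^2+CN^{-d}M^2.
\end{equation}

\emph{The control.} Let $\psi=Kv$, $h_{zy}=-\gamma'(\psi(y)-\psi(z))$ and $\cE(\psi)=\sum r_{zy}(\psi(y)-\psi(z))^2$. Then $|h|^2=\gamma'^2\cE(\psi)$. As $\gamma'(1+K(0,0))\to0$, \eqref{eq:control} gives
\begin{equation}\label{eq:V1}
\cA^hV\le\cA V-\gamma'\cE(\psi)+C\gamma'\norm v^2.
\end{equation}
Let $\psi^-=G\Pi^-v$ and $F_l(x)=(\psi^-(x+e_l)-\psi^-(x))^2$, so that $\cE(\psi^-)=\sum_l\ip{F_l,r^{(l)}_\bullet}$. The function $F_l$ contains only characters with eigenvalue at most $4C_1\gamma\le\Lambda^5N^{-2}$. Since $F_l\ge0$, each of its Fourier coefficients is bounded by the zeroth one. On $\cG$, using \eqref{eq:mob}, we therefore have
\[
\cE(\psi^-)=\sum_l\bigl(\mu_{\bar\rho}(r^{(l)})+o(1)\bigr)\ip{F_l,1}\ge c\norm{\Pi^-v}_{-1}^2.
\]
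Also $\cE(\psi)\ge\frac12\cE(\psi^-)-C\norm{\Pi^+v}_{-1}^2$. For $c_3$ small, \eqref{eq:V0} and \eqref{eq:V1} now give in both cases
\begin{equation}\label{eq:V2}
\cA^hV\le-c\gamma V-\tfrac12\gamma'\cE(\psi)+C\gamma\Lambda\1_{\cG^c}V+CN^{-d}M^2.
\end{equation}

\emph{Integration.} Start from a weighted configuration with $k+1$ particles, $M=0$ and $\norm{v_0}_{-1}\le1$. Use no control before time $t_0$, and the control $h$ afterwards. By \eqref{eq:contr}, $\E V_{t_0}\le C$. Let $t_1=t_0+t$, and let $\tau_s$ be the time spent in $\cG^c$ during $[t_0,s]$. Put $\sigma=t_1\wedge\inf\{s:\tau_s\ge s_*\}$. By \eqref{eq:bad}, $\mathbb P(\sigma<t_1)\le CN^{-c}$.

Multiplying $V$ by $e^{-C\gamma\Lambda\tau_s}$ removes the third term of \eqref{eq:V2}, and this factor stays in $[1/2,1]$ until $\sigma$. We apply Dynkin's formula to the product, first as it stands and then with the extra factor $e^{-c\gamma(t_1-s)}$. As $M^2$ is a submartingale, we get
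\begin{align*}
\E V_\sigma+\gamma'\,\E\int_{t_0}^\sigma\cE(\psi_s)\,ds&\le C+CtN^{-d}\,\E M_\sigma^2,\\
\E[V_\sigma\1_{\sigma=t_1}]&\le Ce^{-c\gamma t}+CtN^{-d}\,\E M_\sigma^2.
\end{align*}
By \eqref{eq:mass}, $\E M_\sigma^2=\gamma'^2\,\E\int_{t_0}^\sigma\cE(\psi_s)ds$. Since $\gamma'tN^{-d}\le\Lambda N^{-d}$, the first line gives $\E M_\sigma^2\le C\gamma'$ and $\E V_\sigma\le C$. The second line, together with Cauchy--Schwarz on $\{\sigma<t_1\}$, then gives
\[
\E\norm{v_\sigma}_{-1}\le C\bigl(e^{-c\gamma t}+N^{-c}\bigr).
\]

Write $v_\sigma=v'+M_\sigma\eta_\sigma/(k+1)$. Then $v'$ has mass zero, and $\norm{\eta_\sigma/(k+1)}_{-1}\le CN^{1-d/2}\le C$. By Lemma \ref{lem:rep} and \eqref{eq:contr},
\[
U(v_0,P_{t_1}u)=\E U(v_\sigma,P_{t_1-\sigma}u)\le C\Lip(u)\,\E\bigl[\norm{v_\sigma}_{-1}+|M_\sigma|\bigr]+\norm u_\infty\E|M_\sigma|.
\]
Inserting the values of $\gamma$ and $\gamma'$ proves (a) and (b).
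\end{proof}

\subsection{Upper bound and cutoff}\label{sec:cutoff}

After a time of order $N^2\log\Lambda$, every bounded function is so regular that it concentrates, both under the law of the process and at equilibrium. If the two laws overlap, its two means must be close.

\begin{proof}[End of the proof of Theorem \ref{th:cutoff}]
Let $\norm f_\infty\le1$. Then $\Lip(f)\le CN^{d/2}$, since $\sum|v(x)|\le CN^{d/2}\norm v_{-1}$ when $M=0$. Any two configurations in $\Omega_{N,k}$ are joined by at most $N^d$ relocations of a particle. A relocation changes a function $u$ by $U(\delta_x-\delta_y,u)$ for some $x,y$, and $\norm{\delta_x-\delta_y}_{-1}^2\le4G(0,0)$. Hence
\[
\max u-\min u\le CN^d\Lambda^{1/2}\Lip(u).
\]
Apply Proposition \ref{prop:smooth}(a), with $t=N^2\Lambda$, a bounded number of times. This gives a time $T=CN^2\Lambda$ with $d_{N,k}(T)\le1/N$, which is the upper bound.

Next apply Proposition \ref{prop:smooth}(b) a bounded number of times, and then (a) once, with $t$ a large multiple of $N^2\log\Lambda$. We obtain a time $s\le CN^2\log\Lambda$, independent of $f$, such that $u=P_sf$ satisfies $\Lip(u)\le\Lambda^{-2}N^{-1}$. Since $T\ge N^2$, we have $\Lip_T(u)\le C\Lip(u)$. Also $g_T\le C\Lambda$. By Proposition \ref{prop:var}, the variance of $u$ under $P_t(\zeta,\cdot)$ is at most $C\Lambda^{-2}$, for every $\zeta\in\Omega_{N,k}$ and $t\le T$. The same bound holds under $\mu_{N,k}$, because $d_{N,k}(T)\le1/N$.

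Take $t=T^{N,k}(1-\epsilon)\le T$. The measure $P_t(\zeta,\cdot)\wedge\mu_{N,k}$ has mass at least $\epsilon$. In $L^2$ of this measure, $u$ is within $C/\Lambda$ of each of the constants $P_tu(\zeta)$ and $\mu_{N,k}(u)$. The triangle inequality gives
\[
\sqrt\epsilon\,\bigl|P_{t+s}f(\zeta)-\mu_{N,k}(f)\bigr|\le C/\Lambda.
\]
This is uniform in $f$ and $\zeta$. So $d_{N,k}(t+s)\le\epsilon$ for large $N$, that is, $T^{N,k}(\epsilon)\le T^{N,k}(1-\epsilon)+s$.
\end{proof}

\appendix

\section{Failure of reversibility and attractiveness}\label{app}

Consider the stirred FEP with particles at $e_1$, $-e_1$ and $e_2$, and no others nearby. The jumps
\[
e_2\to0,\quad e_1\to2e_1,\quad-e_1\to-2e_1,\quad0\to e_2,\quad2e_1\to e_1,\quad-2e_1\to-e_1
\]
form a cycle. The product of the rates is $\kappa^4$ in this direction and $\kappa^5$ in the opposite one. By Kolmogorov's criterion the process is irreversible for $\kappa\ne1$.

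An attractive process satisfies $\cL F(\zeta)\le\cL F(\eta)$ whenever $F$ is increasing, $\zeta\subset\eta$ and $F(\zeta)=F(\eta)$. Take $\zeta=\{0\}$ and $\eta=\{0,e_1\}$. When $F$ is the occupation of $0$, this requires $2d\kappa\ge2d-1$. When $F$ is the occupation of $-e_1$, it requires $\kappa\le1$. So the stirred FEP is not attractive for $\kappa\notin[1-\frac1{2d},1]$.

\begin{thebibliography}{99}

\bibitem{AC} J. Ayre and P. Chleboun. Mixing times for the facilitated exclusion process. arXiv:2402.18999, 2024.

\bibitem{Bis} J.-M. Bismut. \emph{Large Deviations and the Malliavin Calculus}. Birkh\"auser, 1984.

\bibitem{BESS} O. Blondel, C. Erignoux, M. Sasada and M. Simon. Hydrodynamic limit for a facilitated exclusion process. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.}, 56:667--714, 2020.

\bibitem{BES} O. Blondel, C. Erignoux and M. Simon. Stefan problem for a nonergodic facilitated exclusion process. \emph{Probab. Math. Phys.}, 2:127--178, 2021.

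\bibitem{Chen} J. P. Chen. Canonical local equilibrium and cutoff profiles for the symmetric exclusion process on discrete tori. arXiv:2609.10304, 2026.

\bibitem{EM} C. Erignoux and B. Massouli\'e. Cutoff for the transience and mixing time of a SSEP with traps and consequences on the FEP. arXiv:2403.20010, 2024.

\bibitem{ESS} C. Erignoux, A. Shapira and M. Simon. Scaling relations for the CLG's critical exponents. arXiv:2511.08074, 2025.

\bibitem{FS} T. Funaki and H. Spohn. Motion by mean curvature from the Ginzburg--Landau $\nabla\phi$ interface model. \emph{Comm. Math. Phys.}, 185:1--36, 1997.

\bibitem{GS} T. Gobron and E. Saada. Couplings and attractiveness for general exclusion processes. \emph{Ensaios Mat.}, 38:263--313, 2023.

\bibitem{GPV} M. Z. Guo, G. C. Papanicolaou and S. R. S. Varadhan. Nonlinear diffusion limit for a system with nearest neighbor interactions. \emph{Comm. Math. Phys.}, 118:31--59, 1988.

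\bibitem{HM} M. Hairer and J. C. Mattingly. Ergodicity of the 2D Navier--Stokes equations with degenerate stochastic forcing. \emph{Ann. of Math.}, 164:993--1032, 2006.

\bibitem{HKS} J. Hermon, G. Kozma and J. Salez. Universality of cutoff for the exclusion process. arXiv:2609.31187, 2026.

\bibitem{KLS} S. Kim, S. Lee and I. Seo. Facilitated exclusion process in higher dimensions: recurrent structure and transient dynamics. arXiv:2609.18885, 2026.

\bibitem{KL} C. Kipnis and C. Landim. \emph{Scaling Limits of Interacting Particle Systems}. Springer, 1999.

\bibitem{Lac} H. Lacoin. The simple exclusion process on the circle has a diffusive cutoff window. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.}, 53:1402--1437, 2017.

\bibitem{Lig} T. M. Liggett. \emph{Interacting Particle Systems}. Springer, 1985.

\bibitem{Mas} B. Massouli\'e. Cutoff for the mixing time of the facilitated exclusion process. arXiv:2412.04032, 2024.

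\bibitem{Mor} B. Morris. The mixing time for simple exclusion. \emph{Ann. Appl. Probab.}, 16:615--635, 2006.

\bibitem{PS} F. Pedrotti and J. Salez. The local product condition implies cutoff. arXiv:2607.05345, 2026.

\bibitem{RPV} M. Rossi, R. Pastor--Satorras and A. Vespignani. Universality class of absorbing phase transitions with a conserved field. \emph{Phys. Rev. Lett.}, 85:1803--1806, 2000.

\bibitem{Sal} J. Salez. Cutoff for non-negatively curved diffusions. arXiv:2501.01304, 2025.

\bibitem{Yau} H.-T. Yau. Relative entropy and hydrodynamics of Ginzburg--Landau models. \emph{Lett. Math. Phys.}, 22:63--80, 1991.

\end{thebibliography}

\end{document}
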